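\documentclass[a4paper,twoside]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{remark}[lem]{Remark}
\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\T{\mathbb{T}}
\def\BB{\mathbb{B}}\def\E{\mathcal{E}}\def\M{\mathcal{M}}\def\G{\mathcal{G}}
\def\eps{\epsilon}\def\re{\mathrm{Re}\,}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{Hydrodynamic Manifolds and Exponentially Accurate Fluid Closure
for the Nonlinear Boltzmann Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We ask whether the nonlinear hard sphere Boltzmann equation on the torus, with
Knudsen number $\eps$, has an invariant manifold on which the distribution
function is determined by its fluid moments. By spectral analysis, we construct
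such a manifold with dimension of order $\eps^{-3}$, attraction rate of order
$\eps^{-1}$ and radius of order $\eps^2$. We determine the optimal radius of
invariant graphs with small slope, and we show that resonances of shear modes
exclude a $C^2$ manifold of fixed radius. For amplitudes independent of $\eps$,
we construct a well-posed closed fluid system which sums the Chapman--Enskog
series and describes solutions with analytic data up to an error
$O(e^{-c/\eps})$ outside the initial layer.
\end{abstract}

\tableofcontents

\section{Introduction}

A rarefied gas of hard spheres in the periodic box $\T^3=(\R/2\pi\Z)^3$ obeys
the Boltzmann equation
\begin{equation}\label{BE}
\partial_tF+v\cdot\nabla_xF=\frac1\eps Q(F,F),
\end{equation}
where $F=F(t,x,v)$ is the distribution function and $\eps>0$ is the Knudsen
number. Here $Q$ is the symmetric bilinear operator with
$$
Q(F,F)=\int_{\R^3}\int_{\mathbb S^2}|(v-v_*)\cdot\omega|
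\big(F(v')F(v_*')-F(v)F(v_*)\big)\,d\omega\,dv_*,
$$
$v'=v-[(v-v_*)\cdot\omega]\omega$ and $v_*'=v+v_*-v'$.

The methods of Hilbert and of Chapman and Enskog rest on one hypothesis: after
a few collision times, $F$ is a functional of its density, momentum and energy
fields, so that these fields obey a closed system. In geometric terms,
\eqref{BE} should have an attracting invariant manifold parametrized by fluid
fields. This formulation goes back to McKean \cite{McKean}. The existence of
such a \emph{hydrodynamic manifold} is the main question in the account of
Hilbert's sixth problem by Gorban and Karlin \cite{GK}; see also \cite{SR}.
The Chapman--Enskog series answers it only formally. Its Burnett truncation is
unstable at short wavelengths \cite{Bobylev}, and it diverges for certain model
equations \cite{SBD}.

For linearized equations, much is known. McLennan \cite{McLennan} proved
convergence of the series at small wave numbers, Ellis and Pinsky \cite{EP}
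described the five fluid eigenvalues, and Kogelbauer and Karlin \cite{KK}
derived exact closures from the corresponding eigenspaces. Recently, Kogelbauer
\cite{Kog} treated nonlinear hydrodynamic manifolds for a BGK equation with
density-dependent collision rate. For steady one-dimensional Boltzmann flows,
where the space variable plays the role of time, invariant manifolds were
constructed by Liu and Yu \cite{LY}.

For the time-dependent nonlinear Boltzmann equation, the fluid description has
been justified to finite order in $\eps$. We refer to \cite{Nishida,UA} for the
Euler limit with analytic data, to \cite{Caflisch,Lach,Guo} for truncated
expansions, and to \cite{BU} for the incompressible limit. Yang and Zhong
\cite{YZ} obtained convergence rates and initial layer estimates for the
Vlasov--Maxwell--Boltzmann system from first and second order fluid
approximations of the linear semigroups. To our knowledge, neither an exact
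hydrodynamic manifold nor a closure accurate beyond all orders has been obtained
for \eqref{BE}. This paper provides both, and identifies what limits the size
of the former.

Set $F=M+\sqrt Mf$ with $M=(2\pi)^{-3/2}e^{-|v|^2/2}$, and let $\tau=t/\eps$.
Then \eqref{BE} becomes
\begin{equation}\label{eq}
\partial_\tau f=Lf-\eps v\cdot\nabla_xf+\Gamma(f,f),
\end{equation}
where $\Gamma(f,g)=M^{-1/2}Q(\sqrt Mf,\sqrt Mg)$ and $Lf=2\Gamma(\sqrt M,f)$.
Let $P$ be the orthogonal projection of $L^2(\R^3_v)$ onto
$\ker L=\mathrm{span}\{\sqrt M,v\sqrt M,|v|^2\sqrt M\}$. Thus $PL=0$,
$P\Gamma=0$, and $U=Pf$ records the density, momentum and energy of $F$. The
Chapman--Enskog series is the formal series
$\Phi(U)=\sum_{j\ge0}\eps^j\phi_j(U)$ such that $M+\sqrt M\phi_0(U)$ is a local
Maxwellian and
\begin{equation}\label{CE}
P\Phi(U)=U,\qquad
L\Phi+\Gamma(\Phi,\Phi)=\eps\,(I-D\Phi(U)P)(v\cdot\nabla_x\Phi).
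\end{equation}

We use the following notation. Write $\br{v}=(1+|v|^2)^{1/2}$ and
$f=\sum_{k\in\Z^3}\hat f(k,v)e^{ik\cdot x}$. For $\sigma\ge0$, put
$$
|h|_\beta=\big\|\br v^\beta h\big\|_{L^\infty_v},\qquad
\|f\|_\sigma=\sup_k\br k^4e^{\sigma|k|}|\hat f(k)|_3,\qquad
\|f\|^*_\sigma=\sup_k\br k^4e^{\sigma|k|}|\hat f(k)|_2 .
$$
The index $\sigma=0$ is omitted, and $X$ is the Banach space of real functions
with $\|f\|<\infty$. A \emph{solution} is a function which is locally bounded
in $X$, whose Fourier coefficients are continuous in time with values in
$L^2_v$, and which satisfies Duhamel's formula. The positive constants $c,C$
never depend on $\eps$. We assume $0<\eps\le\eps_0$ with $\eps_0$ small.

The linear part of \eqref{eq} acts on the mode $k$ as $B(\eps k)$, where
$B(\xi)=L-iv\cdot\xi$. For $|\xi|\le r_0$ it has five fluid eigenvalues
$\lambda_j(|\xi|)$ with eigenfunctions $\psi_j(\xi)$, see Lemma \ref{spec}.
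Two of them equal the shear eigenvalue $\lambda_\bot(|\xi|)$. Since short waves
decay on the collision time scale, a slow manifold can carry only part of the
Fourier modes. We fix a sufficiently small constant $\gamma_0>0$ and call any
$\gamma\in[\gamma_0,\frac32\gamma_0]$ a \emph{level}. The linear hydrodynamic
space at this level is the space $\E$ of real functions in
$$
\mathrm{span}\big\{e^{ik\cdot x}\psi_j(\eps k)\ :\ \eps|k|\le r_0,\
\re\lambda_j(\eps|k|)>-\gamma\big\},
$$
and $\Pi$ is the spectral projection onto $\E$. The dimension of $\E$ is of
order $\eps^{-3}$, and $P\E$ contains all fluid fields with wave numbers
$|k|\le c/\eps$. A level is called
\begin{itemize}
\item \emph{admissible} if $|\re\lambda_j(\eps|k|)+\gamma|\ge c_1\eps^2$ for
all $j$ and all $\eps|k|\le r_0$;
\item \emph{axial} if $0<\gamma+\lambda_\bot(\eps n)\le\eps^2$ for some integer
$n\ge1$.
\end{itemize}
The constant $c_1$ is given in Lemma \ref{gap}, which shows that every interval
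of levels of length $\eps^2$ contains an admissible one. In particular, there
are levels which are both admissible and axial.

Our first result gives the exact manifold.

\begin{thm}\label{thm1}
There are $c_0,C>0$ such that for every admissible level $\gamma$ and every
$0<\delta\le c_0\eps^2$, there is a map $H:\E\to\ker\Pi\subset X$ with
$$
\mathrm{Lip}\,H\le C\delta\eps^{-2},\qquad
\|H(p)\|=o(\|p\|)\quad\text{as }p\to0,
$$
whose graph $\M=\{p+H(p)\}$ has the following properties.
\begin{enumerate}
\item[\rm(1)] If $\|p\|<\delta$, the solution of \eqref{eq} with data $p+H(p)$
is global and remains on $\M$.
\item[\rm(2)] The fluid moments determine the state:
$\|f-g\|\le C\|Pf-Pg\|$ for $f,g\in\M$.
\item[\rm(3)] If $\|f_0\|\le\delta$, the solution $f$ of \eqref{eq} with data
$f_0$ is global, and there is a solution $g$ of \eqref{eq} on $\M$ with
$\|f-g\|\le C\|f_0\|e^{-\gamma t/\eps}$ for all $t\ge0$.
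\end{enumerate}
\end{thm}

The second result shows that the radius has to shrink with $\eps$. A set is
\emph{locally invariant} if from each of its points there starts a solution of
\eqref{eq} which stays in the set for a positive time.

\begin{thm}\label{thm2}
Let $\gamma$ be any level.
\begin{enumerate}
\item[\rm(1)] Let $H:\{p\in\E:\|p\|<\delta\}\to\ker\Pi$ be Lipschitz, with
$H(0)=0$ and with a locally invariant graph. Then
$$
\mathrm{Lip}\,H\ge c\min\{1,\delta\eps^{-7/4}\},\qquad\text{and}\qquad
\mathrm{Lip}\,H\ge c\min\{1,\delta\eps^{-2}\}\ \text{ if $\gamma$ is axial}.
$$
\item[\rm(2)] For every $\delta>0$ there is $\eps_\delta>0$ such that, for
$\eps<\eps_\delta$, no locally invariant $C^2$ graph over an open subset of
$\E$ is tangent to $\E$ at $0$ and contains the equilibria $F=\rho M$,
$|\rho-1|<\delta$.
\end{enumerate}
\end{thm}

The third result shows that fixed amplitudes can be reached at the price of an
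exponentially small error. Let $S_\eps$ be the Fourier multiplier
$\min\{1,r/(\eps|k|)\}$, where the constant $r>0$ is fixed in \eqref{r}. It is
the identity on wave numbers $|k|\le r/\eps$.

\begin{thm}\label{thm3}
There are $\delta_0,c,C>0$ and maps $\Phi_\eps:PX\to X$ with $\Phi_\eps(0)=0$,
$P\Phi_\eps(U)=U$ and $\mathrm{Lip}\,\Phi_\eps\le C$, such that the system of
five conservation laws
\begin{equation}\label{closed}
\partial_tU+\nabla_x\cdot S_\eps P\big(v\,\Phi_\eps(U)\big)=0
\end{equation}
is globally well posed in $PX$, is linearly stable at $U=0$, and has the
following properties.
\begin{enumerate}
\item[\rm(1)] If $U$ is smooth and $\|U\|\le\delta_0$, then for every $n\ge0$,
$$
\Big\|\Phi_\eps(U)-\sum_{j=0}^n\eps^j\phi_j(U)\Big\|\le C_{n,U}\,\eps^{n+1}.
$$
\item[\rm(2)] Every solution of \eqref{eq} with $\|f\|\le\delta_0$ for
$0\le t\le T$ satisfies there, for every $m\ge1$,
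$$
\|f-\Phi_\eps(Pf)\|\le C\|f_0\|e^{-ct/\eps}
+C_m\eps^m\sup_{[0,t]}\big\||\nabla_x|^mf\big\|.
$$
\item[\rm(3)] Let $\sigma>0$ and $\|f_0\|_\sigma\le\delta\le\delta_0$. Set
$T=\infty$ if $\delta\le c\eps$, and $T=c\sigma/\delta$ otherwise. Then the
solution $f$ of \eqref{eq} with data $f_0$ exists for $0\le t<T$, and there is
a solution $U$ of \eqref{closed} such that
\begin{equation}\label{main}
\|f-\Phi_\eps(U)\|\le C\delta\big(e^{-ct/\eps}+e^{-c\sigma/\eps}\big),
\qquad 0\le t<T.
\end{equation}
\end{enumerate}
\end{thm}

\begin{remark}
{\rm(1)} At admissible axial levels, the least slope of an invariant graph of
radius $\delta\le c_0\eps^2$ is comparable to $\delta\eps^{-2}$. Hence $\eps^2$
is the optimal radius for graphs of small slope. At no level does such a graph
reach the incompressible scaling $\delta\sim\eps$. Theorem \ref{thm2}(2)
assumes no bound on the derivatives of the graph.

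{\rm(2)} The data in \eqref{main} need not be prepared. The estimate covers the
compressible scaling on a fixed time interval, and the incompressible scaling
with small data for all time.

{\rm(3)} Theorem \ref{thm2} concerns graphs over $\E$, and it does not exclude
those which are neither $C^2$ nor of small slope. As with center manifolds, $H$
and $\Phi_\eps$ depend on a cutoff. We do not claim that the distributions on
these manifolds are nonnegative.
\end{remark}

We now explain the method. As in \cite{YZ}, which builds on \cite{EP,BU}, we
split the semigroup into a fluid part and an exponentially decaying remainder.
We also use the second order fluid approximation employed there: on a
microscopic source, the fluid part gains a factor $\eps|k|$, and its leading
term is the convection term of the fluid equations. In \cite{YZ} these facts
enter the forward Duhamel formula. Here we integrate the fluid part backward in
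time and the remainder forward. This is the Lyapunov--Perron method, in the
form used for inertial manifolds \cite{FST,Zelik}. It needs a spectral gap, and
the gaps provided by the lattice have width $\eps^2$.

The convection term also produces the obstruction. A slow shear flow couples
two shear modes which lie on opposite sides of the level $\gamma$ and have
almost the same decay rate. Moreover, a change of the background density tunes
three shear modes into exact resonance. That resonances limit the smoothness of
invariant manifolds is classical, cf. \cite{CLS}.

For Theorem \ref{thm3}, we saturate the transport symbol at $|\xi|=r$ and leave
the collisions unchanged. This opens a gap of order one between all fluid modes
and all kinetic modes, and the modified equation has an exact manifold over all
fluid fields. On analytic solutions, which we estimate in the manner of
\cite{Nishida,UA}, the modification is exponentially small. A related use of
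Fourier truncation and Gevrey regularity for the primitive equations appears in
\cite{TW}.

Section \ref{s2} contains the spectral analysis. In Section \ref{s3} we prove
the nonlinear estimates and construct slow manifolds under a gap condition. The
three theorems are proved in Section \ref{s4}.

\section{Spectral analysis}\label{s2}

\subsection{Spectrum structure of $B(\xi)$}

Write $(g,h)=\int gh\,dv$, without complex conjugation. The operator $B(\xi)$
is symmetric for this pairing. We recall Grad's estimates, cf. \cite{UY}. One
has $L=K-\nu$ with $\nu_0\br v\le\nu(v)\le\nu_1\br v$, and
\begin{equation}\label{grad}
|Kh|_0\le C\|h\|_{L^2},\qquad |Kh|_{\beta+1}\le C_\beta|h|_\beta\ \
(\beta\ge0),\qquad |\Gamma(g,h)|_2\le C|g|_3|h|_3 .
\end{equation}
Note that $\|h\|_{L^2}\le C|h|_2$. Since
$\sum_l\br l^{-4}\br{k-l}^{-4}\le C\br k^{-4}$, we have
\begin{equation}\label{alg}
\|\Gamma(f,g)\|^*_\sigma\le C\|f\|_\sigma\|g\|_\sigma .
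\end{equation}
The same constant works if $e^{\sigma|k|}$ is replaced by any weight $W$ with
$W(k+l)\le W(k)W(l)$.

\begin{lem}[\cite{EP,BU,UY}; see also {\cite[Section 2.2]{YZ}}]\label{spec}
For every sufficiently small $r_0>0$ there is $b\in(0,\nu_0/2]$ with the
following properties.

{\rm(1)} For $\xi=s\omega$, $0\le s\le r_0$, $|\omega|=1$, the operator
$B(\xi)$ has eigenvalues $\lambda_j(s)$, $-1\le j\le3$, which are analytic in
$s$, and eigenfunctions $\psi_j(\xi)$, which are continuous in $s$ in $L^2$.
They satisfy $(\psi_i,\psi_j)=\delta_{ij}$ and, in $L^2$,
\begin{gather*}
\lambda_j(s)=i\mu_js-a_js^2+O(s^3),\qquad \mu_j\in\R,\quad a_j>0,\\
\psi_j=\chi_j+O(s),\qquad
(I-P)\psi_j=iL^{-1}(I-P)(v\cdot\xi\,\chi_j)+O(s^2),
\end{gather*}
where $\{\chi_j(\omega)\}$ is a real orthonormal basis of $\ker L$. The
eigenvalue $\lambda_2=\lambda_3=:\lambda_\bot$ is real. For each unit vector
$w\perp\omega$ one may take $\chi_2=(v\cdot w)\sqrt M$, and the corresponding
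eigenfunction is denoted by $\psi_w(\xi)$.

{\rm(2)} Put $P_j(\xi)h=(h,\psi_j)\psi_j$ for $|\xi|\le r_0$, and $P_j(\xi)=0$
otherwise. For all $\xi\in\R^3$ and $\tau\ge0$,
$$
e^{\tau B(\xi)}=\sum_je^{\tau\lambda_j(|\xi|)}P_j(\xi)+R(\tau,\xi),\qquad
\|R(\tau,\xi)\|_{L^2\to L^2}\le Ce^{-b\tau}.
$$
\end{lem}

We fix $r_0\le1$ so small that
\begin{equation}\label{mono}
cs\le-\frac{d}{ds}\re\lambda_j(s)\le Cs,\qquad |\lambda_j(s)|\le\nu_0/2,
\qquad 0\le s\le r_0 .
\end{equation}
The next lemma transfers these bounds to our norms by the usual bootstrap.

\begin{lem}\label{linf}
The functions $\psi_j(s\omega)$ are bounded and continuous in $s$ in the norm
$|\cdot|_3$, and $|\psi_j-\chi_j|_3\le Cs$. Uniformly in $\xi$,
\begin{gather}
|P_j(\xi)h|_3\le C|h|_2,\qquad
|P_j(\xi)h|_3\le C|\xi||h|_2\ \text{ if }Ph=0,\label{gain}\\
|R(\tau,\xi)h|_3\le Ce^{-b\tau}|h|_3.\label{R1}
\end{gather}
Moreover, for $0\le a\le b/2$ and $-\infty\le\tau_0<\tau$,
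\begin{equation}\label{R2}
e^{a\tau}\Big|\int_{\tau_0}^\tau R(\tau-s,\xi)g(s)\,ds\Big|_3
\le C\sup_{\tau_0<s<\tau}e^{as}|g(s)|_2 .
\end{equation}
\end{lem}

\begin{proof}
The claims on $\psi_j$ follow by applying \eqref{grad} twice in the identities
$$
\psi_j=(\nu+\lambda_j+iv\cdot\xi)^{-1}K\psi_j,\qquad
\nu(\psi_j-\chi_j)=K(\psi_j-\chi_j)-(\lambda_j+iv\cdot\xi)\psi_j .
$$
Together with $(I-P)\psi_j=O(|\xi|)$, they give \eqref{gain}.

Let $y$ be the integral in \eqref{R2}, and normalize the supremum to be $1$.
By Lemma \ref{spec}, $\|y(s)\|_{L^2}\le Ce^{-as}$ for $s\le\tau$. Also,
$$
y(\tau)=\int_{\tau_0}^\tau e^{-(\nu+iv\cdot\xi)(\tau-s)}
\Big(Ky+g-\sum_jP_j(\xi)g\Big)(s)\,ds,
$$
and $\int_{-\infty}^\tau e^{-\nu(\tau-s)}e^{-as}ds\le2\nu^{-1}e^{-a\tau}$.
Hence \eqref{grad} gives first $|y|_1\le Ce^{-a\tau}$ and then
$|y|_3\le Ce^{-a\tau}$. The same two steps, with $g=0$, the rate $b$ and the
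initial value $h-\sum_jP_jh$, prove \eqref{R1}.
\end{proof}

Taking $\xi=0$, $a=0$ and $g$ constant in \eqref{R2}, we get
$|L^{-1}h|_3\le C|h|_2$ when $Ph=0$. We now fix $r\in(0,r_0]$ such that
\begin{equation}\label{r}
\re\lambda_j(|\xi|)\ge-\frac b8,\qquad
\Big|\sum_jP_j(\xi)h-Ph\Big|_3\le\frac12|h|_3\qquad\text{for }|\xi|\le r .
\end{equation}
The constant $\gamma_0$ is chosen small compared with $r^2$, $b$ and the
constants in Lemmas \ref{spec} and \ref{coup}. After that, $\eps_0$ is chosen
small. By \eqref{mono}, all modes in $\E$ have $\eps|k|\le C\sqrt{\gamma_0}\le r$.

\subsection{Gaps and resonances}

We first compute the interaction of shear modes. Its leading term is the
Fourier symbol of the convection term.

\begin{lem}\label{coup}
Let $\xi_1$, $\xi_2$ and $\xi=\xi_1+\xi_2$ be nonzero vectors of length at most
$r_0$, and let $w_1\perp\xi_1$, $w_2\perp\xi_2$, $w\perp\xi$ be unit vectors.
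Then
$$
2\big(\Gamma(\psi_{w_1}(\xi_1),\psi_{w_2}(\xi_2)),\psi_w(\xi)\big)
=-i\big[(w_1\cdot\xi)(w_2\cdot w)+(w_2\cdot\xi)(w_1\cdot w)\big]
+O(|\xi_1|^2+|\xi_2|^2).
$$
\end{lem}

\begin{proof}
Expanding $Q(Me^{u\cdot v},Me^{u\cdot v})=0$ to second order in $u\in\R^3$
gives
$$
2\Gamma\big((v\cdot w_1)\sqrt M,(v\cdot w_2)\sqrt M\big)
=-L\big((v\cdot w_1)(v\cdot w_2)\sqrt M\big).
$$
Since $P\Gamma=0$, only $(I-P)\psi_w$ contributes to the pairing. Since
$w\perp\xi$, we have $P((v\cdot\xi)(v\cdot w)\sqrt M)=0$. By Lemmas \ref{spec}
and \ref{linf}, the left side therefore equals
$$
-i\int(v\cdot w_1)(v\cdot w_2)(v\cdot\xi)(v\cdot w)M\,dv
$$
up to the stated error. Evaluating this Gaussian integral proves the lemma.
\end{proof}

\begin{lem}\label{gap}
{\rm(1)} If $c_1>0$ is small, every interval of levels of length $\eps^2$
contains an admissible level.

{\rm(2)} For every level there is $k\in\Z^3$ such that, with $k'=k+(0,1,0)$,
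$$
\lambda_\bot(\eps|k'|)\le-\gamma<\lambda_\bot(\eps|k|),\qquad
c\sqrt{\gamma_0}\le\eps k_1\le\eps|k'|\le C\sqrt{\gamma_0},
$$
where $c,C$ do not depend on $\gamma_0$. The number
$\Delta=\eps^2+\lambda_\bot(\eps|k|)-\lambda_\bot(\eps|k'|)$ satisfies
$\Delta\le C\eps^{7/4}$, and $\Delta\le C\eps^2$ if the level is axial.
\end{lem}

\begin{proof}
By \eqref{mono}, $-\re\lambda_j$ is an increasing bi-Lipschitz function of
$s^2$. Since $|k|^2$ is an integer, an interval of length $\eps^2$ contains a
bounded number of the values $-\re\lambda_j(\eps|k|)$. This proves (1).

Define $N$ by $\lambda_\bot(\eps N)=-\gamma$, so that $\eps N$ is comparable to
$\sqrt{\gamma_0}$. Choose successively the largest integers $k_1,k_3,k_2\ge0$
with
$$
k_1^2<N^2,\qquad k_1^2+k_3^2<N^2,\qquad k_1^2+k_3^2+k_2^2<N^2 .
$$
Then $|k|<N\le|k'|$, $k_1\ge N-1$, $k_3^2\le2k_1+1$ and $k_2^2\le2k_3+1$. Thus
$$
\Delta\le C\eps^2(1+k_2)\le C\eps^2N^{1/4}\le C\eps^{7/4}.
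$$
If the level is axial, then $0<N^2-n^2\le C$ for an integer $n$. Hence
$k_1\ge n$ and $k_2^2\le C$.
\end{proof}

The linearization at the equilibrium $\rho M$ acts on the mode $k$ as
$\rho L-i\eps v\cdot k=\rho B(\eps k/\rho)$. The next lemma finds a density at
which it has an exact resonance.

\begin{lem}\label{res}
Let $0<\delta\le1/2$. For all sufficiently small $\eps$, there are
$\rho\in(1-\delta,1+\delta)$ and integers $m,n\ge1$ with $4mn\ge m^2+n^2$, such
that $k_\pm=(m,\pm n,0)$ and $k'=k_++k_-$ satisfy
$$
\lambda_\bot(\eps|k_\pm|)>-\gamma_0,\qquad
\lambda_\bot(\eps|k'|)<-\tfrac32\gamma_0,\qquad
\lambda_\bot(\eps|k'|/\rho)=2\lambda_\bot(\eps|k_\pm|/\rho).
$$
Moreover, $\eps|k_\pm|\le C\sqrt{\gamma_0}$.
\end{lem}

\begin{proof}
For small $s>0$ define $\theta(s)$ by
$\lambda_\bot(\theta(s)s)=2\lambda_\bot(s)$. By \eqref{mono}, $\theta$ is
analytic, and $\theta(s)\to\sqrt2$ as $s\to0$. Let $s_0$ be given by
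$\lambda_\bot(s_0)=-\frac9{10}\gamma_0$. The required identity reads
\begin{equation}\label{theta}
2m/|k_\pm|=\theta(\eps|k_\pm|/\rho).
\end{equation}
If $\theta$ is constant, it equals $\theta_*:=\sqrt2$. We then take $\rho=1$
and $m=n$ with $\eps|k_\pm|\to s_0$ as $\eps\to0$.

Otherwise $\theta$ is constant on no interval. So there are
$\rho_1,\rho_2\in(1-\delta,1+\delta)$ and $\theta_*$ with
$\theta(s_0/\rho_1)<\theta_*<\theta(s_0/\rho_2)$. As $\gamma_0$ is small,
$\theta_*$ is close to $\sqrt2$. Choose $m,n$ with $\eps|k_\pm|\to s_0$ and
$2m/|k_\pm|\to\theta_*$. For small $\eps$, the intermediate value theorem gives
a solution $\rho$ of \eqref{theta} between $\rho_1$ and $\rho_2$.

In both cases $m/n$ is close to $1$ and
$\lambda_\bot(\eps|k_\pm|)\to-\frac9{10}\gamma_0$. Also
$\lambda_\bot(\eps|k'|)/\gamma_0\to\lambda_\bot(\theta_*s_0)/\gamma_0$, which
is close to $-\frac95$. The inequalities follow.
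\end{proof}

\section{Slow manifolds}\label{s3}

In this section we treat the original and the saturated transport operators
together. Let $\BB$ act on the mode $k$ as $B(\xi_k)$, where either
\begin{equation}\label{xi}
\text{(a)}\quad\xi_k=\eps k,\qquad\text{or}\qquad
\text{(b)}\quad\xi_k=\eps k\min\{1,r/(\eps|k|)\}.
\end{equation}
In both cases $\xi_0=0$, and $r\eps\le|\xi_k|\le\eps|k|$ for $k\ne0$. We
consider
\begin{equation}\label{gen}
\partial_\tau f=\BB f+\Gamma(f,f),
\end{equation}
which is \eqref{eq} in case (a).

\subsection{Uniform bounds}

\begin{lem}\label{CK}
Let $a,\sigma\ge0$, $\sigma(\tau)=\sigma-a\eps\tau$, and
$J=\{\tau\ge0:\sigma(\tau)\ge0\}$. If $Pg=0$, then
\begin{equation}\label{duh}
\sup_J\Big\|\int_0^\tau e^{(\tau-s)\BB}g(s)\,ds\Big\|_{\sigma(\tau)}
\le C\Big(1+\frac1{a+\eps}\Big)\sup_J\|g(\tau)\|^*_{\sigma(\tau)} .
\end{equation}
There is $c_2>0$ such that, if $\|f_0\|_\sigma\le c_2\min\{1,a+\eps\}$, then
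\eqref{gen} has a solution on $J$ with data $f_0$ and
$\|f(\tau)\|_{\sigma(\tau)}\le C\|f_0\|_\sigma$.
\end{lem}

\begin{proof}
The contribution of $R$ to \eqref{duh} is bounded by \eqref{R2}, because
$\sigma(\tau)$ is nonincreasing. By \eqref{gain} and \eqref{mono}, the fluid
part vanishes for $k=0$, and for $k\ne0$ it contributes the factor
$$
C\int_0^\infty|\xi_k|e^{-(c|\xi_k|^2+a\eps|k|)s}\,ds
\le\frac{C}{|\xi_k|+a}\le\frac C{a+\eps}.
$$
This proves \eqref{duh}. Lemma \ref{linf} also gives
$\|e^{\tau\BB}f_0\|_\sigma\le C\|f_0\|_\sigma$. By \eqref{alg} and $P\Gamma=0$,
the Duhamel map is then a contraction on a ball of radius $C\|f_0\|_\sigma$ for
the norm $\sup_J\|f\|_{\sigma(\tau)}$.
\end{proof}

In particular, with $a=\sigma=0$, data with $\|f_0\|\le c_2\eps$ give global
solutions with $\|f\|\le C\|f_0\|$.

\subsection{Construction under a gap condition}

For $\delta_*>0$ put $N(f)=\min\{1,\delta_*/\|f\|\}^2\,\Gamma(f,f)$. The radial
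retraction onto a ball of a normed space is $2$-Lipschitz. Hence
\begin{equation}\label{N}
\|N(f)-N(g)\|^*\le C\delta_*\|f-g\|,\qquad PN=0,
\end{equation}
and $N(f)=\Gamma(f,f)$ for $\|f\|\le\delta_*$. Consider
\begin{equation}\label{cut}
\partial_\tau f=\BB f+N(f).
\end{equation}
For small $\delta_*$, Lemma \ref{linf} and a contraction on unit time intervals
show that \eqref{cut} has a unique global forward solution for all data in $X$.
In particular, small solutions of \eqref{gen} are unique.

\begin{lem}\label{LP}
Let $0<d\le\gamma\le b/2$, and assume that
$|\re\lambda_j(|\xi_k|)+\gamma|\ge d$ whenever $|\xi_k|\le r_0$. Let $\Pi$ act
on the mode $k$ as the sum of those $P_j(\xi_k)$ with
$\re\lambda_j(|\xi_k|)>-\gamma$. There are $c_3,C>0$, independent of $\gamma$
and $d$, such that for $\delta_*\le c_3d$ there is a map $H:\Pi X\to\ker\Pi$
with the following properties.
\begin{enumerate}
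\item[\rm(1)] $\mathrm{Lip}\,H\le C\delta_*/d$ and $\|H(p)\|=o(\|p\|)$ as
$p\to0$. The graph $\M$ of $H$ is forward invariant under \eqref{cut}.
\item[\rm(2)] If $\partial_\tau g=\BB g+N(g)+e$ on $(-\infty,0]$ and
$\sup_{\tau\le0}e^{\gamma\tau}\|g\|<\infty$, then
$$
\mathrm{dist}(g(0),\M)\le Cd^{-1}\sup_{\tau\le0}e^{\gamma\tau}\|e(\tau)\|^* .
$$
\item[\rm(3)] For each solution $f$ of \eqref{cut} on $[0,\infty)$, there is a
solution $g$ on $\M$ with
$\|f(\tau)-g(\tau)\|\le Ce^{-\gamma\tau}\|f(0)\|$ for $\tau\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\overline{B(\xi)}=B(-\xi)$, the projection $\Pi$ preserves real
functions. It is uniformly bounded by \eqref{gain}. For a function $g$ on $\R$
define
$$
\G g(\tau)=\int_{-\infty}^\tau e^{(\tau-s)\BB}(I-\Pi)g(s)\,ds
-\int_\tau^\infty e^{(\tau-s)\BB}\Pi g(s)\,ds .
$$
Then $(\partial_\tau-\BB)\G g=g$. With the weight $e^{\gamma\tau}$, each fluid
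mode contributes at most $C|\re\lambda_j+\gamma|^{-1}$, and $R$ is handled by
\eqref{R2}. Therefore
\begin{equation}\label{green}
\sup_\R e^{\gamma\tau}\|\G g\|\le Cd^{-1}\sup_\R e^{\gamma\tau}\|g\|^* .
\end{equation}

Put $[f]=\sup_{\tau\le0}e^{\gamma\tau}\|f(\tau)\|$. The operator
$e^{\tau\BB}(I-\Pi)$ has norm at most $Ce^{-(\gamma+d)\tau}$ on $X$. Letting
the initial time in Duhamel's formula tend to $-\infty$, we see that a function
with $[f]<\infty$ solves \eqref{cut} on $(-\infty,0]$ with $\Pi f(0)=p$ if and
only if
\begin{equation}\label{fix}
f=e^{\tau\BB}p+\G\big(1_{\tau\le0}N(f)\big),\qquad\tau\le0 .
\end{equation}
We have $[e^{\tau\BB}p]\le C\|p\|$. By \eqref{N} and \eqref{green}, the right
side of \eqref{fix} has Lipschitz constant $C\delta_*/d\le1/2$ in $f$. So there
is a unique solution $f_p$, and $[f_p-f_{p'}]\le C\|p-p'\|$. Define
$$
H(p)=f_p(0)-p=\G\big(1_{\tau\le0}N(f_p)\big)(0).
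$$
The Lipschitz bound follows from \eqref{N} and \eqref{green}. The graph $\M$
consists of the values at time $0$ of all solutions with $[f]<\infty$. This
class is preserved by forward continuation and time translation, so $\M$ is
forward invariant.

The same construction applies with $(\gamma-d/2,d/2)$ in place of $(\gamma,d)$,
and by uniqueness it gives the same $f_p$. Thus
$\|f_p(\tau)\|\le Ce^{(\gamma-d/2)|\tau|}\|p\|$. Let $\vartheta\in(0,1]$
satisfy $(1+\vartheta)(\gamma-d/2)=\gamma$. Since
$\|N(f)\|^*\le C\|f\|^{1+\vartheta}$, we get
$\|H(p)\|\le Cd^{-1}\|p\|^{1+\vartheta}$. This proves (1).

In (2), we may assume that the right side is finite. Then $g$ satisfies
\eqref{fix} with $p=\Pi g(0)$ and the additional term $\G(1_{\tau\le0}e)$.
Hence $[g-f_p]\le2[\G(1_{\tau\le0}e)]$, which proves (2).

For (3), let $p=\Pi f(0)$ and $q=f(0)-f_p(0)$. Then $\Pi q=0$ and
$\|q\|\le C\|f(0)\|$. Extend $f$ by $f_p$ for $\tau<0$, so that it has the jump
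$q$ at $\tau=0$. By \eqref{N} and \eqref{green}, the equation
$$
y=-1_{\tau\ge0}\,e^{\tau\BB}q+\G\big(N(f+y)-N(f)\big),\qquad\tau\in\R,
$$
has a solution with $\sup_\R e^{\gamma\tau}\|y\|\le C\|q\|$. The function
$g=f+y$ has no jump, solves \eqref{cut} on $\R$, and satisfies $[g]<\infty$. So
it lies on $\M$, and the proof is complete.
\end{proof}

\section{Hydrodynamic manifolds}\label{s4}

\subsection{Existence}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
Apply Lemma \ref{LP} in case (a) of \eqref{xi}, with $d=c_1\eps^2$ and
$\delta_*=A\delta$. The constant $A$ is fixed below, and $c_0$ is then taken
small. We obtain $H$ with $\mathrm{Lip}\,H\le CA\delta\eps^{-2}\le1$.

By Lemma \ref{CK}, data with $\|f_0\|\le2\delta$ give a global solution of
\eqref{eq} with $\|f\|\le C\delta$. If $A\ge C$, this is also the solution of
\eqref{cut}, and (1) follows. The solution $g$ in Lemma \ref{LP}(3) satisfies
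$\|g\|\le C'\delta$ for $\tau\ge0$, with $C'$ independent of $A$. If also
$A\ge C'$, then $g$ solves \eqref{eq}, which proves (3).

Finally, \eqref{r} gives $\|Pp\|\ge\frac12\|p\|$ for $p\in\E$. For $f=p+H(p)$
and $g=p'+H(p')$, it follows that
$$
\|Pf-Pg\|\ge\big(\tfrac12-C\,\mathrm{Lip}\,H\big)\|p-p'\|\ge c\|f-g\|
$$
when $c_0$ is small. This proves (2).
\end{proof}

\subsection{Optimal size}

Suppose that the graph of a Lipschitz map $H$ is locally invariant, and write
$f(p)=p+H(p)$. Along a solution on the graph, $p=\Pi f$ solves the ordinary
differential equation
$$
p'=V(p):=\BB p+\Pi\Gamma(f(p),f(p))
$$
in the finite-dimensional space $\E$. In this subsection $\BB$ refers to case
(a) of \eqref{xi}.

\begin{proof}[\bf Proof of Theorem \ref{thm2}(1)]
Let $\Lambda=\mathrm{Lip}\,H$, and let $\eta>0$ be a small constant to be
fixed. We may assume $\Lambda\le\eta$. Take $k,k',\Delta$ from Lemma \ref{gap}.
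Let $e_1,e_2,e_3$ be the standard basis, and let $w$ be a unit vector
orthogonal to $k$ and $e_2$. Define
$$
E_0=2\,\re\big(e^{ix_2}\psi_{e_1}(\eps e_2)\big),\qquad
E_1=2\br k^{-4}\,\re\big(e^{ik\cdot x}\psi_w(\eps k)\big),\qquad
\ell(g)=\br{k'}^4\big(\hat g(k'),\psi_w(\eps k')\big).
$$
Then $E_0,E_1\in\E$ have bounded norms, $|\ell(g)|\le C\|g\|^*$, and $\ell=0$
on $\E$. With $\lambda=\lambda_\bot(\eps|k|)$ and
$\lambda'=\lambda_\bot(\eps|k'|)$, we have $\BB E_1=\lambda E_1$ and
$\ell\circ\BB=\lambda'\ell$. By Lemmas \ref{coup} and \ref{gap}, the number
$\kappa=2\ell(\Gamma(E_0,E_1))$ satisfies
\begin{equation}\label{kappa}
|\kappa|\ge\eps k_1-C\gamma_0\ge c\sqrt{\gamma_0}.
\end{equation}

Put $\varphi=\ell\circ H$. We apply $\ell$ to \eqref{eq} along a solution on
the graph. Since $\varphi$ is Lipschitz, this shows that at every point $p$ it
has a one-sided derivative in the direction $V(p)$, equal to
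$\lambda'\varphi(p)+\ell(\Gamma(f(p),f(p)))$. Consequently, for any $C^1$ path
$p(\tau)$ in the ball and almost every $\tau$,
\begin{equation}\label{path}
\Big|\frac d{d\tau}\varphi(p)-\lambda'\varphi(p)
-\ell\big(\Gamma(f(p),f(p))\big)\Big|\le C\Lambda\|p'-V(p)\| .
\end{equation}

We use two paths on $[0,\tau_1]$, where $\tau_1=\eta/\Delta$. Let
$\alpha=c'\min\{\delta,\Delta\}$, with $c'$ so small that both paths stay in
the ball of radius $\delta$. The first is the solution $\bar p$ of
$\bar p'=V(\bar p)$, $\bar p(0)=\alpha E_0$. The operators $e^{\tau\BB}\Pi$ are
uniformly bounded for $\tau\ge0$, and $\BB E_0=\lambda_\bot(\eps)E_0$.
Duhamel's formula and a continuity argument give
$$
\|\bar p-\alpha E_0\|\le C\alpha(\eps^2+\alpha)\tau_1\le C\eta\alpha,
\qquad\text{hence}\qquad \|f(\bar p)-\alpha E_0\|\le C\eta\alpha .
$$
The second path is $p=\bar p+\beta E_1$, where
$\beta(\tau)=\eta\alpha e^{\lambda\tau}$. It satisfies
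$\|f(p)-f(\bar p)-\beta E_1\|\le C\eta\beta$. By \eqref{alg},
$$
\big\|\Gamma(f(p),f(p))-\Gamma(f(\bar p),f(\bar p))
-2\alpha\beta\,\Gamma(E_0,E_1)\big\|^*\le C\eta\alpha\beta .
$$
In particular,
$p'-V(p)=\Pi\Gamma(f(\bar p),f(\bar p))-\Pi\Gamma(f(p),f(p))$ has norm at most
$C\alpha\beta$.

Now set $z=(\varphi(p)-\varphi(\bar p))/\beta$, so that $|z|\le C\Lambda$.
Applying \eqref{path} to both paths gives
$$
|z'-(\lambda'-\lambda)z-\kappa\alpha|\le C\eta\alpha\qquad
\text{a.e. on }[0,\tau_1].
$$
By \eqref{kappa}, we can fix $\eta$ independently of $\eps$ so that
$C\eta\le|\kappa|/2$. Integration then yields
$$
\tfrac12|\kappa|\alpha\tau_1\le C\Lambda(1+\Delta\tau_1)\le C\Lambda .
$$
Thus $\Lambda\ge c\min\{1,\delta/\Delta\}$, and the bounds on $\Delta$ in Lemma
\ref{gap} complete the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}(2)]
We may assume $\delta\le1/2$. Suppose that such a graph exists. Let
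$f_\rho=(\rho-1)\sqrt M$, let $T_\rho$ be the tangent space at $f_\rho$, and
put $\BB_\rho=\rho L-\eps v\cdot\nabla_x$. Local invariance gives, mode by
mode,
$$
Df(p)V(p)=\BB f(p)+\Gamma(f(p),f(p)).
$$
Differentiating at an equilibrium, where $V=0$, shows that
$\BB_\rho T_\rho\subset T_\rho$.

We first identify $T_\rho$. Let $\E_\rho$ be obtained from $\E$ by replacing
each $\psi_j(\eps k)$ by $\psi_j(\eps k/\rho)$, and let $\Pi_\rho$ be the
corresponding projection. We claim that $T_\rho=\E_\rho$ for $|\rho-1|<\delta$.
Both spaces depend continuously on $\rho$, so the set where they agree is
closed. It contains $\rho=1$. Near one of its points, $T_\rho$ is the graph of
a linear map $\Psi_\rho:\E_\rho\to\ker\Pi_\rho$, and
$\BB_\rho\Psi_\rho=\Psi_\rho\BB_\rho$.

If $\Psi_\rho\ne0$, then an eigenvalue $\rho\lambda_j(\eps|k|/\rho)$ on
$\E_\rho$ is also an eigenvalue on $\ker\Pi_\rho$. Its real part is at least
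$-C\gamma_0>-\rho b$. By Lemma \ref{spec}(2), it must equal
$\rho\lambda_{j'}(\eps|l|/\rho)$ for an index $(j',l)$ which does not occur in
$\E$ and has $\eps|l|\le C\sqrt{\gamma_0}$. There are finitely many such pairs
of analytic functions of $\rho$, and the two members of each pair differ at
$\rho=1$. Hence $\Psi_\rho=0$ except at isolated points, and by continuity also
at those points. So the set is open, and the claim follows.

Now take $\rho,k_\pm,k'$ from Lemma \ref{res}. Near $f_\rho$, we can write the
manifold as $f_\rho+p+H_\rho(p)$ with $p\in\E_\rho$. Here $H_\rho$ is $C^2$,
takes values in $\ker\Pi_\rho$, and vanishes at $0$ together with its
derivative. Let $w_+=e_3$, $w_-=(n,m,0)/|k_-|$, and
$$
E_\pm=e^{ik_\pm\cdot x}\psi_{w_\pm}(\eps k_\pm/\rho),\qquad
\ell(g)=\big(\hat g(k'),\psi_{e_3}(\eps k'/\rho)\big),\qquad
\lambda=\rho\lambda_\bot(\eps|k_\pm|/\rho).
$$
By Lemma \ref{res}, $E_\pm$ lie in the complexification of $\E_\rho$, $\ell$
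vanishes on $\E_\rho$, and
$$
\BB_\rho E_\pm=\lambda E_\pm,\qquad \ell\circ\BB_\rho=2\lambda\ell .
$$
Let $A$ be the symmetric bilinear form $\frac12D^2(\ell\circ H_\rho)(0)$. The
function $g=f-f_\rho$ solves $\partial_\tau g=\BB_\rho g+\Gamma(g,g)$. We apply
$\ell$ to this equation on the manifold and collect the terms of second order
in $p$. This gives
$$
2A(p,\BB_\rho p)-2\lambda A(p,p)=\ell(\Gamma(p,p)),\qquad p\in\E_\rho .
$$
After polarization and complexification, we obtain
$$
\ell(\Gamma(E_+,E_-))=(\lambda+\lambda-2\lambda)A(E_+,E_-)=0 .
$$
On the other hand, with $s=\eps|k_\pm|/\rho\le C\sqrt{\gamma_0}$, Lemma
\ref{coup} gives
$$
2|\ell(\Gamma(E_+,E_-))|\ge\frac{2mn}{m^2+n^2}\,s-Cs^2\ge\frac s2-Cs^2>0 .
$$
This contradiction proves the theorem.
\end{proof}

\subsection{Exponentially accurate closure}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
In this proof $\BB$ refers to case (b) of \eqref{xi}, that is,
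$\BB=L-\eps v\cdot\nabla_xS_\eps$. We have $\|\BB g\|^*\le C\|g\|$. Equation
\eqref{eq} reads
\begin{equation}\label{defect}
\partial_\tau f=\BB f+\Gamma(f,f)+D_\eps f,\qquad
D_\eps=-\eps v\cdot\nabla_x(I-S_\eps).
\end{equation}
The operator $D_\eps$ vanishes on the modes $\eps|k|\le r$. Hence
\begin{equation}\label{D}
\|D_\eps g\|^*\le C_m\eps^m\big\||\nabla_x|^mg\big\|,\qquad m\ge1 .
\end{equation}

\emph{Construction of $\Phi_\eps$.} By \eqref{r}, Lemma \ref{LP} applies with
$\gamma=b/4$, $d=b/8$ and a small $\delta_*$ independent of $\eps$. Now $\Pi$
contains all five fluid modes for every $k$, and
$\|\Pi-P\|_{X\to X}\le1/2$. Thus $\|Pp\|\ge\frac12\|p\|$ on $\Pi X$. The
identity $P\Pi P=(I-(P-\Pi)^2)P$, in which $(P-\Pi)^2$ commutes with $P$, shows
that $P:\Pi X\to PX$ is onto. As $\mathrm{Lip}\,H\le C\delta_*$ is small, the
map $p\mapsto P(p+H(p))$ is a bi-Lipschitz bijection from $\Pi X$ onto $PX$.

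Let $\Phi_\eps(U)$ be the unique point of $\M$ with moments $U$. The map
$g\mapsto g-\Phi_\eps(Pg)$ is Lipschitz and vanishes on $\M$. Therefore
\begin{equation}\label{dist}
\|g-\Phi_\eps(Pg)\|\le C\,\mathrm{dist}(g,\M),\qquad g\in X .
\end{equation}
The operator $\nabla_xS_\eps$ is bounded, so \eqref{closed} is an ordinary
differential equation in $PX$ with a globally Lipschitz vector field. Since
$PL=0$ and $PN=0$, its solutions are exactly the moments of the solutions of
\eqref{cut} on $\M$. As $H(p)=o(\|p\|)$, its linearization at $0$ is conjugate
to $\eps^{-1}\BB$ on $\Pi X$. This operator generates a bounded semigroup, and
its eigenvalues $\eps^{-1}\lambda_j(|\xi_k|)$ have negative real part for
$k\ne0$. We take $\delta_0$ small compared with $\delta_*$.

\smallskip
\emph{Proof of (1).} We first construct a formal solution
$\sum_j\eps^jg_j(\tau)$ of \eqref{eq} whose coefficients are polynomials in
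$\tau$. Given $m$, insert the weight $W(k)=(1+\theta|k|)^m$ into the norms. It
satisfies $W(k+l)\le W(k)W(l)$. Since $U$ is smooth, its weighted norm is at
most $2\delta_0$ for small $\theta>0$. By \eqref{alg}, the equation
$$
g_0=U-L^{-1}\Gamma(g_0,g_0)
$$
has a unique solution of weighted norm at most $C\delta_0$. By uniqueness of
small solutions at each point $x$, it is the local Maxwellian $\phi_0(U)$. The
operator $L_U=L+2\Gamma(g_0,\cdot)$ is inverted on $\ker P$ by a Neumann
series, and its inverse is bounded from the weighted norm $\|\cdot\|^*$ to the
weighted norm $\|\cdot\|$. As $m$ is arbitrary, $g_0$ is smooth in $x$ and
$L_U^{-1}$ preserves smoothness.

For $j\ge1$ we have to solve
\begin{equation}\label{rec}
\partial_\tau g_j-L_Ug_j=G_j:=-v\cdot\nabla_xg_{j-1}
+\sum_{i=1}^{j-1}\Gamma(g_i,g_{j-i}),\qquad Pg_j(0)=0 .
\end{equation}
This problem has exactly one polynomial solution, namely
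$$
Pg_j=\int_0^\tau PG_j\,ds,\qquad
(I-P)g_j=-\sum_{i\ge0}L_U^{-i-1}\partial_\tau^i\big((I-P)G_j+L_UPg_j\big),
$$
where the sum is finite. By induction, $g_j$ has degree at most $j$, and all
$x$-derivatives of its coefficients belong to $X$.

Let $\Phi$ be the series in \eqref{CE}. The equation
$\partial_\tau\tilde U=-\eps P(v\cdot\nabla_x\Phi(\tilde U))$ with
$\tilde U(0)=U$ has a formal power series solution in $\eps$ whose coefficients
are polynomials in $\tau$. By \eqref{CE}, $\Phi(\tilde U)$ solves \eqref{eq}
formally. So its coefficients are polynomial solutions of \eqref{rec}, and they
coincide with the $g_j$. At $\tau=0$ we find $g_j(0)=\phi_j(U)$.

Put $g=\sum_{j\le n}\eps^jg_j$ and $e=\partial_\tau g-\BB g-N(g)$. In the next
estimates the constants depend on $n$ and $U$. The error $e$ is the sum of
three terms, which we measure in $\|\cdot\|^*$.
\begin{itemize}
\item The residual of $g$ in \eqref{eq} is at most $C\eps^{n+1}\br\tau^{2n}$,
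by \eqref{rec}.
\item The term $D_\eps g$ is at most $C\eps^{n+1}\br\tau^n$, by \eqref{D}.
\item The term $\Gamma(g,g)-N(g)$ vanishes when $\eps\br\tau$ is small, because
$\|g_0\|\le\delta_*/2$. Otherwise it is at most
$C\br\tau^{2n}\le C\eps^{n+1}\br\tau^{3n+1}$.
\end{itemize}
Hence $\sup_{\tau\le0}e^{\gamma\tau}\|e\|^*\le C\eps^{n+1}$. Since $Pg(0)=U$,
Lemma \ref{LP}(2) and \eqref{dist} prove (1).

\smallskip
\emph{Proof of (2).} Extend $f$ by $e^\tau f_0$ for $\tau<0$. The extension
solves \eqref{cut} with a source $e$. For $\tau<0$ we have
$\|e\|^*\le C\|f_0\|$, and for $\tau\ge0$ we have $e=D_\eps f$. Lemma
\ref{LP}(2), after a translation of time, gives
$$
\mathrm{dist}(f(\tau),\M)\le C\sup_{s\le\tau}e^{-\gamma(\tau-s)}\|e(s)\|^* .
$$
Now (2) follows from \eqref{D} and \eqref{dist}.

\smallskip
\emph{Proof of (3).} Let $c_4\le c_2$ be a small constant, and assume
$\delta_0\le c_4$. Take $a=0$ if $\delta\le c_4\eps$, and $a=\delta/c_4$
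otherwise. By Lemma \ref{CK}, the data $f_0$ give a solution $f$ of \eqref{eq}
and a solution $\tilde f$ of \eqref{gen} in case (b), with
$$
\|f(\tau)\|_{\sigma-a\eps\tau}+\|\tilde f(\tau)\|_{\sigma-a\eps\tau}
\le C\delta .
$$
We restrict them to the interval $J$ on which
$\sigma'(\tau)=\sigma/2-a\eps\tau\ge0$. In the variable $t$, this interval
contains $[0,T)$. By \eqref{defect}, the difference $y=f-\tilde f$ solves
$$
\partial_\tau y=\BB y+\Gamma(f+\tilde f,y)+D_\eps f,\qquad y(0)=0 .
$$
If $\eps\le\sigma$, then
$$
\|D_\eps f\|^*_{\sigma'(\tau)}
\le C\delta\sup_{|k|>r/\eps}\eps|k|e^{-\sigma|k|/2}
\le C\delta e^{-r\sigma/(4\eps)} .
$$
This source is supported on the modes with $|\xi_k|=r$, where
$\re\lambda_j\le-cr^2$. By Lemma \ref{linf}, its Duhamel integral obeys the
same bound in $\|\cdot\|_{\sigma'(\tau)}$. For the quadratic term we use
\eqref{alg}, \eqref{duh} and $\delta(1+(a+\eps)^{-1})\le2c_4$. We obtain
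$$
\sup_J\|y\|_{\sigma'(\tau)}\le Cc_4\sup_J\|y\|_{\sigma'(\tau)}
+C\delta e^{-r\sigma/(4\eps)} .
$$
For small $c_4$ this gives
\begin{equation}\label{diff}
\sup_J\|f-\tilde f\|\le C\delta e^{-r\sigma/(4\eps)} .
\end{equation}
If $\eps>\sigma$, then \eqref{diff} follows directly from
$\|f\|+\|\tilde f\|\le C\delta$.

Finally, $\|\tilde f\|\le C\delta_0\le\delta_*$ on $J$. So $\tilde f$ agrees
there with the global solution of \eqref{cut} with data $f_0$. Lemma
\ref{LP}(3) provides a solution $g$ on $\M$ with
$\|\tilde f-g\|\le C\delta e^{-\gamma t/\eps}$ on $J$. Then $U=Pg$ solves
\eqref{closed}, and $g=\Phi_\eps(U)$. Together with \eqref{diff}, this gives
\eqref{main} and completes the proof.
\end{proof}

\end{document}
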